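# Bose-Einstein supersolid without an ansatz: the exact ground state to Bogoliubov order in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bosons whose repulsion has a negative Fourier component are expected to condense into a modulated wavefunction. We determine their exact ground state at high density $n$ and coupling $1/n$, with the thermodynamic limit taken first. The energy per volume is $ne+b+o(1)$. Here $e$ is the lowest Gross-Pitaevskii energy over all patterns, and $b$ is the lowest Bogoliubov zero-point energy among the patterns that attain $e$. On every fixed length scale the ground state converges, along subsequences, to a mixture of phase coherent condensates that solve both minimizations. Neither uniqueness, periodicity, nor a gap is assumed. For isotropic interactions in two or more dimensions, including the softened dipolar one, modulation sets in before the coupling reaches $0.945$ times that of the roton instability.

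---

Gross observed in 1957 that one condensate wavefunction can carry both phase coherence and a periodic density [1], and Rydberg gases later suggested a realization [2,3]. Li, Liu and Lin [4] identified two ingredients of such a Bose-Einstein supersolid: a negative minimum of the interaction at finite momentum, and a wavelength longer than the distance between bosons. For a softened dipolar repulsion they compared a uniform condensate, three lattice condensates and an insulating crystal, and they tested quadratic fluctuations numerically. Monte Carlo studies of related models support this picture [3,5]. Within Gross-Pitaevskii theory, Lewin and Nam proved that a negative Fourier component produces nonuniform ground states at strong coupling [6].

For the many-body problem, mean-field theory is known to give the leading energy [7]. Bogoliubov's correction has been derived for finite systems with finitely many nondegenerate condensates [8], or with one condensate up to translations [9]. It has also been derived in slowly growing boxes when the Fourier transform is nonnegative [10]. In the thermodynamic limit it is established for uniform gases, namely the charged gas, a soft gas of positive type, and the dilute gas [11]. None of these results covers a supersolid, whose condensate is extended, nonuniform, continuously degenerate and gapless. For the interaction of Ref. [4] the optimal pattern is not even known rigorously.

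This Letter proves the two-term expansion in that situation, at every coupling. We first describe the optimal condensates and obtain a variational upper bound. We then prove the matching lower bound by pinning a small fraction of the bosons. Finally we compare the result with the uniform superfluid and the insulating crystal.

***Hamiltonian and main result.*** Set $\hbar^2/2m=1$, and place $N=nL^d$ bosons on a torus $\Lambda$ of side $L$ in dimension $d\ge1$:

$$H=-\sum_i\Delta_i+\frac1n\sum_{i<j}V_L(x_i-x_j).\tag{1}$$

Here $V_L$ is the periodization of an even continuous function $V$ with Fourier transform $U(k)=\int Ve^{-ik\cdot x}dx$. We assume $V(0)>0$ and, for some $s>d$,

$$0\le V(x)\le C(1+|x|)^{-s},\qquad |U(k)|\le C(1+|k|)^{-s}.\tag{2}$$

The sign of $U$ is arbitrary. Put $\|U\|=(2\pi)^{-d}\int|U|$. The ground state $\Psi$, of energy $E(n,L)$, is unique, strictly positive, $C^1$ and translation invariant. Its one-body density matrix is $\gamma$, with $\gamma(x,x)=n$.

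The model of Ref. [4], in units of its core radius, has $d=2$, $n=\tilde n$ and

$$V=\lambda v,\qquad v(r)=\min(1,r^{-3}),\qquad\lambda=r_d\sqrt{\tilde n}.$$

Since $\Delta v=9r^{-5}1_{r>1}-3\delta(r-1)$, we have $\hat v(k)=6\pi J_0(k)/k^2+O(k^{-7/2})$ at large $k$. Thus (2) holds and $U$ changes sign.

To allow every pattern, periodic or not, we call a translation invariant probability law $P$ on nonnegative functions $\psi\in H^1_{\rm loc}(\mathbb R^d)$ a *condensate*. A randomly shifted crystal is an example. With $\square=(0,1)^d$, its density is $\mathbb E_P\int_\square\psi^2$ and its energy is $\mathcal E(P)=T+I$, where

$$T=\mathbb E_P\int_\square|\nabla\psi|^2,\qquad I=\tfrac12\mathbb E_P\int_\square\psi^2\,(V*\psi^2).$$

Let $e$ be the infimum of $\mathcal E$ at density one, and let $\mathcal M$ be the set of minimizers.

**Lemma 1.** *(a) Every minimizing sequence has a subsequence that converges in law, in $L^2_{\rm loc}$, to some $P\in\mathcal M$. In any almost surely convergent coupling, $\mathbb E\|\psi_j-\psi\|_{H^1}^2\to0$ on every cube.*

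*(b) There is $\mu>0$ with the following property. Put $D=-\Delta+V*\psi^2-\mu$, and let $K$ have kernel $\psi(x)V(x-x')\psi(x')$. For every $P\in\mathcal M$ we have $T+2I=\mu$, and almost surely $\psi$ is smooth with*

$$D\psi=0,\qquad D+2K\ge0,\qquad 0<c\le\psi\le C,\qquad|\nabla\psi|\le C.\tag{3}$$

In particular $(\psi w,D\psi w)=\int\psi^2|\nabla w|^2\ge0$, where $(\cdot,\cdot)$ is the $L^2$ product.

We define the zero-point energy in cubes $Q=(0,\ell)^d$ with integer $\ell$. Let $G>-1$ be a real symmetric operator of finite rank with range in $H_0^1(Q)$. It specifies a squeezed vacuum with density matrix $\gamma_G=\frac14G^2(1+G)^{-1}$ and pairing $\alpha_G=\frac12G-\gamma_G$. In this state the Bogoliubov Hamiltonian of $\psi$ has expectation

$$\mathcal B_\psi(G)=\tfrac14{\rm Tr}\,[DG^2(1+G)^{-1}]+\tfrac12{\rm Tr}\,[KG].\tag{4}$$

Set

$$\beta_\ell(\psi)=\inf_G\mathcal B_\psi(G),\qquad B(P)=\lim_{\ell\to\infty}\ell^{-d}\,\mathbb E_P\beta_\ell,\qquad b=\inf_{P\in\mathcal M}B(P).\tag{5}$$

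We check below that the limit exists and that $-\frac12\|U\|\le b\le0$.

**Theorem.** *Under assumption (2),*

$$\lim_{n\to\infty}\ \limsup_{L\to\infty}\left|\frac{E(n,L)}{L^d}-ne-b\right|=0.\tag{6}$$

*Let $n,L\to\infty$ with $E/L^d-ne\to b$, as happens whenever $L$ grows fast enough. Then there are a subsequence and a condensate $P\in\mathcal M$ with $B(P)=b$ such that*

$$\frac1n\sum_i\delta_{x_i}\to\psi^2dx,\qquad\frac{\gamma(x,x')}{n}\to\mathbb E_P[\psi(x)\psi(x')]\ge c^2.\tag{7}$$

*The first limit is in law for the vague topology, with positions drawn from $\Psi^2$ and $\psi$ drawn from $P$. The second is locally uniform.*

The idea of the proof is as follows. Density fluctuations in $\Psi$ can be macroscopic, because the position and orientation of the pattern are undetermined. Revealing a small fraction of the bosons determines the pattern everywhere, whatever it is. By symmetry, the remaining bosons keep their mean kinetic and pair energies, while their fluctuations drop to the size of shot noise. An uncertainty relation then bounds the kinetic cost of those fluctuations and reproduces (4).

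Treating part of the bosons as classical goes back to Lévy-Leblond and to Lieb and Yau [12]. Lewin used it to obtain the leading energy with an error of the same order as $b$ [7]. The new step is to extract the sharp second term, uniformly in the volume.

***Stability of the optimal condensates.*** We prove Lemma 1. Since $V$ is bounded below near the origin,

$$\mathbb E_P\Big(\int_\square\psi^2\Big)^2\le CI.\tag{8}$$

A minimizing sequence is tight in $L^2_{\rm loc}$ by Rellich's theorem, and (8) preserves its density in the limit. Both $T$ and $I$ are lower semicontinuous. The limit therefore lies in $\mathcal M$, and $T$ converges. Weak convergence together with convergence of norms gives (a).

Mixing laws shows that the minimal energy is convex in the density. Let $\mu\ge e>0$ be a subgradient at density one. Every $P\in\mathcal M$ then minimizes $\mathcal E-\mu\times\text{density}$.

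For real $h\in C_c^\infty$, let $\delta_h(\psi)$ be the change of $\int(|\nabla\psi|^2-\mu\psi^2)+\frac12\iint V\psi^2\psi^2$ under $\psi\to\psi+h$. Take a randomly shifted cubic lattice of spacing $R$. Add a translate of $h$ at each lattice point where this alone would lower the energy, and take the modulus. The new law is translation invariant. Its grand energy per volume changes by at most

$$R^{-d}\big[\mathbb E_P\min(\delta_h,0)+O(R^{-s})\big].$$

Taking $R$ large forces $\delta_h\ge0$ almost surely, first for a countable dense set of $h$ and then for all $h$. The first and second variations give $D\psi=0$ and $D+2K\ge0$. The latter excludes $\psi\equiv0$.

Test the equation with $\zeta^2\psi$, where $\zeta=\exp(-|x-z|)$:

$$\int|\nabla(\zeta\psi)|^2+\int\zeta^2\psi^2\,(V*\psi^2)=(\mu+1)\int\zeta^2\psi^2.$$

All three integrals are almost surely finite, since their means are finite. Dividing space into small cubes and using Cauchy-Schwarz bounds the second below by $c(\int\zeta^2\psi^2)^2$. Hence the local $H^1$ norms of $\psi$ are bounded uniformly in $z$.

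Theorem 2.5 of Ref. [6] applies to such solutions. It states that they are smooth, that they and their derivatives are bounded, and that a nonzero nonnegative solution has a positive lower bound. The constants depend only on $V$, $\mu$ and $d$. This proves (3), and averaging $\psi D\psi=0$ gives $T+2I=\mu$. ∎

To interpret (5), restrict $G$ to finitely many modes and compress $D$ and $K$ to those modes. Then

$$\mathcal B_\psi(G)=\tfrac14{\rm Tr}\big[(D+2K)(1+G)+D(1+G)^{-1}\big]-\tfrac12{\rm Tr}(D+K).$$

Its infimum is $\frac12[\sum_j\omega_j-{\rm Tr}(D+K)]$, where the Bogoliubov frequencies $\omega_j$ are the singular values of $\sqrt{D+2K}\sqrt D$. This is at least $-\frac14\|\sqrt{D+2K}-\sqrt D\|_2^2$. The Powers-Størmer inequality $\|\sqrt A-\sqrt{A'}\|_2^2\le\|A-A'\|_1$ [13] now gives

$$0\ge\beta_\ell\ge-\tfrac12\|1_QK1_Q\|_1\ge-\tfrac12\|U\|\int_Q\psi^2.$$

The last step writes $K$ as an integral of rank-one operators. Direct sums over disjoint cubes show that $\mathbb E_P\beta_\ell$ is subadditive, so the limit in (5) exists.

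***Variational upper bound.*** Fix $P\in\mathcal M$, $\ell$ and $\delta>0$. Each $\mathcal B_\psi(G)$ is continuous under locally uniform convergence of functions obeying (3). Countably many $G$ therefore suffice in (5). By monotone convergence, we can choose $G_\psi$ measurably from a finite list so that

$$\ell^{-d}\mathbb E_P\mathcal B_\psi(G_\psi)\le\ell^{-d}\mathbb E_P\beta_\ell+\delta.$$

Let $\eta=\ell^{-d}\mathbb E_P{\rm Tr}\,\gamma_{G_\psi}$ and $n_0=n-\eta+\delta$.

Draw $\psi$ from $P$, and tile a large cube of side $R$ by translates of $Q$. Let $G$ be the direct sum of the operators chosen for the corresponding translates of $\psi$. Displace its squeezed vacuum by $\phi=\sqrt{n_0}\,\psi$, cut off within unit distance of the boundary of the large cube. By Wick's rule the pair density is

$$\phi_x^2\phi_y^2+\phi_x^2\gamma_G(y,y)+\phi_y^2\gamma_G(x,x)+\phi_x\phi_yG(x,y)+\gamma_G(x,x)\gamma_G(y,y)+\gamma_G(x,y)^2+\alpha_G(x,y)^2.$$

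The last three terms contribute $O(1/n)$ to the energy per volume. Average over $P$ and let $R\to\infty$ at fixed $n$. The mean density tends to $n+\delta$, and the energy per volume becomes

$$n_0T+\frac{n_0^2}{n}I+\ell^{-d}\mathbb E_P\mathcal B_\psi(G_\psi)+\mu\eta+O(1/n)=ne+\mu\delta+\ell^{-d}\mathbb E_P\mathcal B_\psi(G_\psi)+O(1/n).$$

Here we used $T+2I=\mu$.

Now fill the torus with independent copies of this mixed state. The interaction per volume between different copies vanishes as $R\to\infty$. For fixed large $R$, the law of large numbers gives at least $N$ particles with probability tending to one as $L\to\infty$. Because $V\ge0$, the ground state energy at fixed coupling is nonnegative and increases with the particle number. Taking $\delta\to0$, $\ell\to\infty$ and the infimum over $P$, we obtain

$$\limsup_{n\to\infty}\ \limsup_{L\to\infty}\ (E/L^d-ne)\le b.\tag{9}$$

***Pinning a fraction of the bosons.*** The lower bound is contained in the following statement.

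**Proposition 2.** *Suppose $n,L\to\infty$ and $b_n:=E/L^d-ne\to b_*<+\infty$. Then, along a subsequence, (7) holds for some $P\in\mathcal M$ with $B(P)\le b_*$.*

Together with (9), this proves the Theorem. Indeed, a failure of the lower bound in (6) would give a diagonal sequence with $b_*<b$.

Fix $0<\theta<1/4$. Constants may now depend on $\theta$, but not on $n$ or $L$. Draw the positions from $\Psi^2$, and independently draw an integer $m$ uniformly from $[\theta N,2\theta N]$. Write $\mathbb E$ for the full average and $\langle\cdot\rangle$ for the average conditioned on $m,x_1,\dots,x_m$. Put $M=N-m$ and $\bar n=M/L^d\ge n/2$.

The density, fluctuations and covariance of the unpinned bosons are

$$\rho=\psi^2=\frac1{\bar n}\Big\langle\sum_{i>m}\delta_{x_i}\Big\rangle,\qquad q(f)=\frac1{\sqrt{\bar n}}\sum_{i>m}f(x_i)-\sqrt{\bar n}\int\rho f,$$

$$S(f,f')=\langle q(f)q(f')\rangle=\int\rho ff'+\iint g(x,x')f(x)f'(x').$$

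Their pair density is thus $\bar n^2\rho\otimes\rho+\bar ng$. We also define

$$\sigma_i=\nabla_i\ln\Psi-\nabla\ln\psi(x_i),\qquad t=\Big\langle\sum_{i>m}|\sigma_i|^2\delta_{x_i}\Big\rangle.$$

Given also $x_i$, the mean of $\sigma_i$ is zero. The kinetic energy of the unpinned bosons is therefore exactly $\bar n\int|\nabla\psi|^2+t(\Lambda)$. The measure $t$ is the remainder in the Hoffmann-Ostenhof inequality [14].

By symmetry, the total kinetic energy at fixed $m$ is $N/M$ times the mean for the unpinned bosons. The corresponding factor for the interaction is $N(N-1)/[M(M-1)]\ge N^2/M^2$. Hence, at fixed $m$,

$$E\ge n\,\mathbb E\Big[\int|\nabla\psi|^2+\tfrac12\iint V_L\rho\rho\Big]+\frac n{\bar n}\,\mathbb E\Big[t(\Lambda)+\tfrac12\iint V_Lg\Big].$$

Extended periodically, $\psi$ defines a condensate of density one, so the first term is at least $neL^d$. Multiply by $\bar n/n$ and average over $m$. Let $P_n$ be the resulting law of $\psi$, and put $\bar g(x-x')=\mathbb Eg(x,x')$. Then

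$$\frac n2\big[\mathcal E(P_n)-e\big]+\Theta_n\le b_n+2\theta|b_n|,\qquad\Theta_n:=\mathbb E\,t(\square)+\tfrac12\int_{\mathbb R^d}V\bar g.\tag{10}$$

We next bound the fluctuations. Let $\bar f=N^{-1}\sum_{i\le N}f(x_i)$ and $Z=\sum_{i\le m}[f(x_i)-\bar f]$. The identity $\sum_{i>m}f(x_i)=\frac Mm\sum_{i\le m}f(x_i)-\frac NmZ$ gives

$$q(f)=-\frac{N(Z-\langle Z\rangle)}{m\sqrt{\bar n}},\qquad\int\rho f-\frac1n\sum_{i\le N}f(x_i)=\frac{MZ-N\langle Z\rangle}{m\bar n}.\tag{11}$$

Given $m$ and the unordered configuration, $Z$ is a centered sample sum drawn without replacement. Its convex moments are at most those for sampling with replacement [15]. Thus

$$\mathbb EZ^2\le n\|f\|_2^2,\qquad\mathbb EZ^4\le C\,\mathbb E\Big(\sum_if(x_i)^2\Big)^2.$$

Since $V\ge c$ near zero and $E\le CnL^d$, the particle number in a unit cube has second moment at most $Cn^2$. It follows that, at every $m$,

$$\mathbb ES(f,f)\le C\|f\|_2^2,\qquad\mathbb E\,q(f)^4\le C_f,\tag{12}$$

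where the second bound is for fixed bounded $f$ of compact support.

Applied to plane waves, (12) bounds the Fourier coefficients of $\bar g$. For integrable $W$ this gives

$$\Big|\int_{\mathbb R^d}W\bar g\Big|\le CL^{-d}\sum_{k\in(2\pi/L)\mathbb Z^d}|\hat W(k)|.\tag{13}$$

Taking $W=V$ in (10) shows that $b_*$ is finite and that

$$\mathbb E\,t(\square)\le C,\qquad\mathcal E(P_n)\to e.\tag{14}$$

We also need test functions that depend on the pinned positions. For this we use the martingale argument behind the pinning lemma of Ref. [16]. Let

$$Y_m=\mathbb E\Big[\sum_{i\le N}f(x_i)\,\Big|\,x_1,\dots,x_m\Big],$$

and let $h_f(x)$ be the value of $Y_{m+1}-Y_m$ when $x_{m+1}=x$. It is linear in $f$. By symmetry, for any bounded $u$, which may depend on the pinned positions,

$$S(u,f)=\int\rho\,u\,h_f.\tag{15}$$

At fixed $m$, the increment has mean square $L^{-d}\mathbb E\int\rho h_f^2$. The increments are orthogonal. By (12) at $m=\lceil\theta N\rceil$, their mean squares from that index on sum to at most $Cn\|f\|_2^2$. Averaging over the roughly $\theta N$ values of $m$ yields

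$$\mathbb E\int_\Lambda\rho h_f^2\le C\|f\|_2^2.\tag{16}$$

***Kinetic cost of the fluctuations.*** Take finitely many test functions $f_a$ and vector fields $X_a$, all smooth and compactly supported. Put $\xi_i=\bar n^{-1/2}\sum_aX_a(x_i)q(f_a)$. Integrating by parts in $x_i$ and using (15), we find

$$-2\Big\langle\sum_{i>m}\sigma_i\cdot\xi_i\Big\rangle=\sum_a\Big[S\big(\rho^{-1}\nabla\!\cdot\!(\rho X_a),f_a\big)+\int\rho X_a\cdot\nabla f_a\Big]=\sum_a\int(h_{f_a}-f_a)\nabla\!\cdot\!(\rho X_a).$$

Cauchy-Schwarz gives an inequality of Cramér-Rao type:

$$\Big|\sum_a\int(h_{f_a}-f_a)\nabla\!\cdot\!(\rho X_a)\Big|^2\le4\,t({\rm supp}\,X)\Big[\sum_{a,a'}S(f_a,f_{a'})\int\rho X_a\cdot X_{a'}+\mathcal R\Big].\tag{17}$$

The remainder is $\mathcal R=\bar n^{-1/2}\sum_{a,a'}\langle q(X_a\cdot X_{a'})q(f_a)q(f_{a'})\rangle$. By (12), $\mathbb E|\mathcal R|=O(n^{-1/2})$. This is the only cubic fluctuation term in the proof.

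We now pass to the limit. First take a subsequence on which $n^{-1}\sum_i\delta_{x_i}$ converges in law. This is possible because its mean is Lebesgue measure.

Let $\mathcal D\subset C_c^\infty(\mathbb R^d)$ be a real subspace with a countable basis. Choose it to contain the integer translates of a nonzero bump $0\le f_0\in C_c^\infty(\square)$. Require it also to contain a $C^1$-dense subset of $C_c^\infty(Q')$ for each open cube $Q'$ with integer corners. By (12), (14) and (16), the following variables are tight for $f,f'$ in the basis:

- $\psi$ in $L^2_{\rm loc}$, and $t$ in the vague topology;
- $\psi h_f$ in $H^{-1}_{\rm loc}$;
- the numbers $S(f,f')$ and $\int_\Lambda\rho h_f^2$.

Pass to a further subsequence. By Skorokhod's theorem, the pinned configurations can be coupled so that these variables converge almost surely, and so that the remainders built from basis elements tend to zero. From now on a subscript $n$ marks quantities before the limit.

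By Lemma 1, the limit $\psi$ has a law $P\in\mathcal M$, and we may assume $\psi_n\to\psi$ in $H^1_{\rm loc}$ almost surely. The second identity in (11) shows that $\psi^2dx$ is the limit in law of $n^{-1}\sum_i\delta_{x_i}$. This proves the first half of (7) and shows that $P$ does not depend on $\theta$.

The functions $\psi_nh_{f,n}$ converge weakly in $L^2_{\rm loc}$, and we call the limit $\psi h_f$. The integrand on the left of (17) equals

$$(\psi_nh_{f_a,n}-\psi_nf_a)(\psi_n\nabla\cdot X_a+2X_a\cdot\nabla\psi_n).$$

The first factor converges weakly and the second strongly. Therefore (15) and (17) hold in the limit for test functions in $\mathcal D$, with $\mathcal R=0$. Also $\mathbb E\,t(Q')\le\liminf\mathbb E\,t_n(Q')$, and the fourth moment bound gives $\mathbb ES_n(f,f')\to\mathbb ES(f,f')$.

Fix $\varepsilon>0$. Apply Gram-Schmidt to obtain a basis $f_1,f_2,\dots$ of $\mathcal D$ that is orthonormal for

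$$[f,f']=S(f,f')+\varepsilon\int\rho ff'.$$

Put $w_a=h_{f_a}-f_a$. The matrix $S(f_a,f_{a'})$ is at most the identity. Thus (17) and duality give $w_a\in H^1_{\rm loc}$ and

$$\sum_a\int_{Q'}\rho|\nabla w_a|^2\le4\,t(Q').\tag{18}$$

By (15), $\int\rho f_0w_a=S(f_0,f_a)-\int\rho f_0f_a$. Bessel's inequality then yields

$$\sum_a\Big(\int\rho f_0w_a\Big)^2\le S(f_0,f_0)+\varepsilon^{-1}\int\rho f_0^2.$$

Combining this with (18), (3) and Poincaré's inequality gives

$$\mathbb E\sum_a\int_\square\big(w_a^2+|\nabla w_a|^2\big)\le C_\varepsilon.\tag{19}$$

The same bound holds on every integer translate of $\square$.

***Recovering the zero-point energy.*** Define $\Gamma(\psi f,\psi f')=S(f,f')-\int\rho ff'$ for $f,f'\in\mathcal D$. By (15), this equals $\sum_a[f',f_a]\int\rho fw_a$. For $\varphi,\varphi'\in\psi\mathcal D$, Cauchy-Schwarz gives

$$\Gamma(\varphi,\varphi')^2\le\sum_a(\psi w_a,\varphi)^2\,\big[(1+\varepsilon)\|\varphi'\|_2^2+\Gamma(\varphi',\varphi')\big].\tag{20}$$

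Taking $\varphi'=\varphi$ and using (19) shows that $\Gamma$ extends, almost surely, to a bounded symmetric operator on $L^2(Q)$. Since $S\ge0$, we have $\Gamma\ge-1$.

Choose $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$ and $|\nabla\chi|\le C$, equal to one at distance at least one from the boundary. Set

$$G=\frac{\chi\Gamma\chi}{1+\varepsilon},\qquad u_a=\chi\psi w_a\in H_0^1(Q).$$

Applying (20) to $\chi\varphi$ and $\chi\varphi'$ gives

$$(1+\varepsilon)(\varphi,G\varphi')^2\le\sum_a(u_a,\varphi)^2\,\big(\varphi',(1+G)\varphi'\big).$$

The choice $\varphi'=(1+G)^{-1}G\varphi$ turns this into

$$(1+\varepsilon)\,G^2(1+G)^{-1}\le\sum_a|u_a\rangle\langle u_a|.\tag{21}$$

Thus $G$ is Hilbert-Schmidt, and the first trace in (4) is finite. Its finite spectral truncations are admissible in (5). Since $K$ is trace class on $Q$, it follows that $\mathcal B_\psi(G)\ge\beta_\ell(\psi)$.

We have $(u_a,Du_a)=\int\rho|\nabla(\chi w_a)|^2$. Use (18) in the interior of $Q$ and (19) in its boundary layer. With $A(x,x')=\chi(x)V(x-x')\chi(x')$ and $g=\psi\Gamma\psi$, the result is

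$$\mathbb E\,t(Q)+\tfrac12\mathbb E\,{\rm Tr}(Ag)\ge(1+\varepsilon)\,\mathbb E_P\beta_\ell-C_\varepsilon\ell^{d-1}.\tag{22}$$

It remains to compare the left side with $\Theta_n$. The spectral theorem and (12) give $\mathbb E|{\rm Tr}(A'g_n)|\le C\|A'\|_1$ for every symmetric trace class operator $A'$ on $L^2(Q)$. Fatou's lemma gives the same bound for $g$. The means converge when $A'$ has finite rank and range in $\mathcal D$. Such operators are dense in the trace class, and $A$ is trace class because $U$ is integrable. Hence $\mathbb E\,{\rm Tr}(Ag_n)\to\mathbb E\,{\rm Tr}(Ag)$.

By translation invariance,

$$\ell^{-d}\,\mathbb E\,{\rm Tr}(Ag_n)=\int V\kappa_\ell\,\bar g_n,\qquad\kappa_\ell(x)=\ell^{-d}\int\chi(y+x)\chi(y)\,dy.$$

By (13) and (2), the error in replacing $\kappa_\ell$ by one is, as $n,L\to\infty$, at most

$$C\big\|U-(2\pi)^{-d}\,U*\hat\kappa_\ell\big\|.$$

This vanishes as $\ell\to\infty$. Indeed $\hat\kappa_\ell\ge0$ and $\kappa_\ell\to1$ pointwise, so $(2\pi)^{-d}\hat\kappa_\ell$ is an approximate identity.

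Divide (22) by $\ell^d$, and let $\ell\to\infty$ and then $\varepsilon\to0$. We obtain $\liminf\Theta_n\ge B(P)$. Now (10) gives $B(P)\le b_*+2\theta|b_*|$. Since $P$ is independent of $\theta$, we conclude that $B(P)\le b_*$.

***Phase coherence.*** Only the second half of (7) is left. Fix the pinned positions and normalize $\Psi$ in the other variables. Let $F(x)\in L^2(\Lambda^{M-1})$ be $L^{d/2}$ times this function with one boson placed at $x$. Then

$$\|F(x)\|=\psi_n(x),\qquad\frac{\gamma(x,x')}n=\mathbb E\big(F(x),F(x')\big),\qquad t_n=\bar n\,\|\nabla F-F\nabla\ln\psi_n\|^2dx.$$

In terms of the limiting function $\psi$,

$$\nabla\frac F\psi=\frac{\nabla F-F\nabla\ln\psi_n}{\psi}+\frac F{\psi_n}\nabla\frac{\psi_n}{\psi}.$$

Both terms tend to zero in mean square on every cube, by (14) and Lemma 1. Poincaré's inequality gives $F-\psi F_0\to0$ in mean square, for a vector $F_0$ independent of $x$. Taking norms shows that $\|F_0\|\to1$ in mean square.

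Hence $\gamma/n\to\mathbb E_P[\psi\otimes\psi]$ in $L^2_{\rm loc}$. The convergence is locally uniform because $|\nabla\gamma|/n\le(E/N)^{1/2}\le C$. This completes the proofs of Proposition 2 and the Theorem. ∎

***Compared with the uniform superfluid and the insulating crystal.*** Write $V=\lambda v$. The function $e(\lambda)$ is concave, vanishes at zero, and is at most $\lambda\hat v(0)/2$. Equality therefore holds exactly up to some $\lambda_c\in[0,\infty]$. When $\hat v$ takes negative values, the roton of the uniform state becomes unstable at

$$\lambda_r=\min_{\hat v(k)<0}\frac{k^2}{2|\hat v(k)|}.$$

**Corollary.** *(a) For $\lambda<\lambda_c$, the only optimal condensate is $\psi\equiv1$, and*

$$b=\frac12\int\frac{dk}{(2\pi)^d}\Big[\sqrt{k^4+2k^2U(k)}-k^2-U(k)\Big].\tag{23}$$

*(b) For $\lambda>\lambda_c$, the function $\psi$ in (7) is nonconstant with positive probability. If $\hat v$ takes a negative value, this probability is one for large $\lambda$.*

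*(c) If $\hat v$ takes a negative value, $v$ is radial and $d\ge2$, then $\lambda_c<0.945\,\lambda_r$.*

For (a), choose $\lambda<\lambda'<\lambda_c$ and write $\mathcal E_\lambda=(1-\lambda/\lambda')T+(\lambda/\lambda')\mathcal E_{\lambda'}$. A minimizer must have $T=0$, and Jensen's inequality then forces $\psi\equiv1$.

To evaluate $b$, let $\bar G(k)$ be the expectation of $G$ in the normalized plane wave on $Q$. Convexity of $x^2/(1+x)$ gives

$$\mathcal B_1(G)\ge\ell^d\int\frac{dk}{(2\pi)^d}\Big[\frac{k^2\bar G^2}{4(1+\bar G)}+\frac{U\bar G}2\Big].$$

Pointwise minimization yields the lower bound in (23). Conversely, take $G=\chi\Gamma\chi$, where $\Gamma(k)>-1$ is an even continuous Fourier multiplier of compact support. The argument for (21) gives $G^2(1+G)^{-1}\le\chi\Gamma^2(1+\Gamma)^{-1}\chi$. The same integral, with $\Gamma$ in place of $\bar G$, is then an upper bound up to $o(\ell^d)$. Optimizing over $\Gamma$ proves (23).

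For (b), random constants have energy at least $\lambda\hat v(0)/2>e$. Moreover, a constant solution satisfies (3) only if $k^2+2\mu\hat v(k)/\hat v(0)\ge0$ for all $k$. This fails at large $\lambda$, since $\mu\ge e\ge c\lambda$ by (8).

For (c) we use the triangular resonance familiar from Ref. [17]. Let $k_0$ be a wave number attaining $\lambda_r$. Take

$$\psi^2=1+u,\qquad u=\tfrac1{10}\sum_{j=1}^6e^{ik_j\cdot x}\ge-0.3,$$

where the $k_j$ form a regular hexagon of radius $k_0$. With a bar for the spatial mean, the energy relative to the uniform state is

$$\frac{k_0^2}4\Big[\overline{u\ln(1+u)}-\frac\lambda{\lambda_r}\overline{u^2}\Big].$$

Expanding $u\ln(1+u)=\int_0^1u^2(1+\tau u)^{-1}d\tau$ with its exact remainder gives

$$u\ln(1+u)\le u^2-\frac{u^3}2+\frac{u^4}3-\frac{u^5}4+\frac{2u^6}7.$$

The moments of $10u$ of orders two to six count closed walks on the triangular lattice. They are $6,12,90,360,2040$. Hence $\overline{u\ln(1+u)}<0.945\,\overline{u^2}$, which proves (c). ∎

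Both regimes occur for the softened dipolar interaction, in agreement with the mean-field results of Ref. [6]. To see that $\lambda_c>0$, subtract the positive definite function $(1+r^2)^{-3/2}$ from $v$. The remainder $v_2$ is nonnegative and has a finite second moment. The inequality $(y^2-1)(z^2-1)\ge-(y-z)^2$ then gives

$$\mathcal E-\tfrac12\lambda\hat v(0)\ge\Big(1-\frac\lambda2\int|x|^2v_2\Big)T,$$

which is nonnegative for small $\lambda$.

In an insulating crystal of disjoint localized orbitals, $\gamma$ vanishes beyond the size of one orbital. By (7), the exact ground state has $\gamma\ge c^2n/2$ at any fixed distance once $n$, and then $L$, is large. This excludes such a crystal with orbitals of bounded size, whatever the number of bosons per site. Also, (3) holds at every coupling. The instability reported in Ref. [4] at large $r_d$ therefore cannot occur for a true minimizer.

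In conclusion, for every $\lambda>\lambda_c$ the exact high-density ground state is locally a mixture of stable coherent condensates, with positive weight on modulated ones. Its energy is given by Bogoliubov theory to second order. When several patterns share the mean-field energy, the ground state selects those of least zero-point energy, which is the order-by-disorder mechanism of magnetism [18].

The theorem gives no rate for the remainder, and assumption (2) omits the discontinuous soft disk. The order it establishes holds on each fixed length scale as $n\to\infty$. We have not proved that the optimal pattern is exactly triangular, nor that the order has infinite range at fixed density.

**References**

[1] E. P. Gross, Phys. Rev. **106**, 161 (1957).

[2] N. Henkel, R. Nath and T. Pohl, Phys. Rev. Lett. **104**, 195302 (2010).

[3] F. Cinti *et al.*, Phys. Rev. Lett. **105**, 135301 (2010).

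[4] X. Li, W. V. Liu and C. Lin, arXiv:1005.4027.

[5] S. Saccani, S. Moroni and M. Boninsegni, arXiv:1101.2600; T. Macrì, F. Maucher, F. Cinti and T. Pohl, arXiv:1212.6934; F. Cinti *et al.*, arXiv:1302.4576.

[6] M. Lewin and P. T. Nam, *Positive-density ground states of the Gross-Pitaevskii equation*, arXiv:2310.03495.

[7] M. Lewin, P. T. Nam and N. Rougerie, Adv. Math. **254**, 570 (2014); M. Lewin, arXiv:1510.04407, Sec. 3.

[8] R. Seiringer, Commun. Math. Phys. **306**, 565 (2011); M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Commun. Pure Appl. Math. **68**, 413 (2015); P. T. Nam and R. Seiringer, arXiv:1402.1153.

[9] M. Brooks and R. Seiringer, Probab. Math. Phys. **3**, 939 (2022).

[10] J. Dereziński and M. Napiórkowski, arXiv:1305.3641.

[11] E. H. Lieb and J. P. Solovej, Commun. Math. Phys. **217**, 127 (2001); A. Giuliani and R. Seiringer, arXiv:0811.1166; S. Fournais and J. P. Solovej, arXiv:2108.12022; G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, arXiv:2609.25314.

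[12] J.-M. Lévy-Leblond, J. Math. Phys. **10**, 806 (1969); E. H. Lieb and H.-T. Yau, Commun. Math. Phys. **112**, 147 (1987).

[13] R. T. Powers and E. Størmer, Commun. Math. Phys. **16**, 1 (1970).

[14] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).

[15] W. Hoeffding, J. Am. Stat. Assoc. **58**, 13 (1963), Theorem 4.

[16] A. Montanari, Eur. Trans. Telecommun. **19**, 385 (2008); P. Raghavendra and N. Tan, Proc. SODA 2012, p. 373.

[17] D. A. Kirzhnits and Yu. A. Nepomnyashchii, Sov. Phys. JETP **32**, 1191 (1971); Y. Pomeau and S. Rica, Phys. Rev. Lett. **72**, 2426 (1994).

[18] J. Villain, R. Bidaux, J.-P. Carton and R. Conte, J. Phys. (Paris) **41**, 1263 (1980); E. F. Shender, Sov. Phys. JETP **56**, 178 (1982).
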